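\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem*{example*}{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\kk}{\mathbf k}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\slm}{\mathfrak{sl}_m}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\ADO}{\mathrm{ADO}}
\newcommand{\Rv}{\check R}
\newcommand{\ve}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\cN}{\mathsf N}
\newcommand{\cS}{\mathsf S}
\newcommand{\cE}{\mathsf E}
\newcommand{\cW}{\mathsf W}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\sgn}{sgn}
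\DeclareMathOperator{\rot}{rot}

\begin{document}

\title{Quantum $\gl_{m|n}$ and Kauffman states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We express the Links--Gould invariant of $U_q(\gl_{m|1})$ as a sum of monomials indexed by $m$-tuples of Kauffman states. For an alternating diagram no two terms cancel. This proves Ishii's conjecture that the Links--Gould polynomial of an alternating knot is alternating. The formula comes from a planar model which exists for every $\gl_{m|n}$. With the same model we prove the conjectures of De Wit--Ishii--Links and of Geer--Patureau-Mirand on specializations at roots of unity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Alexander and Links--Gould}

The Alexander polynomial $\Delta_L(t)$ has two local descriptions:
\begin{enumerate}
\item it is the Reshetikhin--Turaev invariant of $U_q(\gl_{1|1})$ \cite{Vir06,Sar15}, and
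\item it is a sum of monomials over the Kauffman states of a diagram \cite{Kau83}.
\end{enumerate}
The second is close to Floer theory. Kauffman states generate a complex for knot Floer homology \cite{OS03}. They also explain the theorem of Crowell and Murasugi \cite{Cro59,Mur58} that the coefficients of $\Delta_L$ alternate in sign when $L$ is alternating. Ellis, Petkova and V\'ertesi \cite{EPV19} connected Floer theory to the first description. They showed that tangle Floer homology categorifies the $U_q(\gl_{1|1})$ intertwiners, in a basis indexed by sets of gaps between the strands. Manion \cite{Man19} proved a similar result for the Kauffman-state bimodules of Ozsv\'ath and Szab\'o \cite{OS18}.

The first description extends to higher rank. The smallest typical representations of $U_q(\gl_{m|n})$ give the two-variable Links--Gould invariants $\LG^{m,n}_L(t,q)$ \cite{LG92,DKL99,DIL05}. Here $\LG^{1,1}=\Delta$, and $\LG^{2,1}$ is the Links--Gould polynomial, usually written in the variables $t_0=t^{-1}$ and $t_1=tq^2$. One hopes that these invariants have Floer theories of their own; see \cite{ALR23} for a proposal. A first question is how much of the structure of the Alexander polynomial they share. Three conjectures make this precise.

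Ishii \cite{Ish06} conjectured that the Crowell--Murasugi theorem extends: if $L$ is an alternating knot and $\LG^{2,1}_L=\sum a_{ij}t_0^it_1^j$, then the nonzero numbers $(-1)^{i+j}a_{ij}$ all have the same sign. There is extensive numerical evidence \cite{GL24}.

De Wit, Ishii and Links \cite{DIL05} conjectured that $\LG^{m,n}_L(t,e^{\pi i/m})=\Delta_L(t^m)^n$, and proved this for $n=1$. The case $m=1$ is due to Kohli and Patureau-Mirand \cite{Koh16,KPM17}.

Geer and Patureau-Mirand \cite{GPM08} conjectured that $\LG^{m,1}$ specializes to the invariant of Akutsu, Deguchi and Ohtsuki \cite{ADO92} attached to the $(m+1)$-dimensional representations of quantum $\mathfrak{sl}_2$ at a root of unity. The case $m=2$ was proved by skein theory in \cite{GHKST25}.

To our knowledge, all three have remained open in general.

\subsection{States in pairs}\label{ssec:pairs}

The Kauffman states of a diagram turn out to be enough for every $\gl_{m|1}$. One takes $m$ of them and lets them interact in pairs.

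Cut an oriented link $L$ open, and let $D$ be a connected diagram of the resulting $(1,1)$-tangle, with the open strand running upward. Let $w$ be its writhe and $r$ its clockwise rotation number. Rotate a crossing so that both strands point upward, and call its corners $\cN,\cW,\cS,\cE$. A \emph{Kauffman state} $x$ marks one corner $x(c)$ at each crossing $c$, so that each bounded region has one mark and the two unbounded regions have none. Its weight $\langle x\rangle$ is the product of the following local weights.
\[
\begin{array}{l|cccc}
 & \cN & \cW & \cS & \cE\\ \hline
\text{positive crossing} & 1 & 1 & -t & t\\
\text{negative crossing} & 1 & t^{-1} & -t^{-1} & 1
\end{array}
\]

Let $x$ and $y$ be states. In each region where their marks differ, draw an arc from the mark of $x$ to the mark of $y$. These arcs join at the crossings to form disjoint oriented loops. Let $\rot(x,y)$ be the number of clockwise loops minus the number of counterclockwise loops. Put
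\[
J(x,y)=\rot(x,y)+\sum_c\sgn(c)\,j_c(x,y),
\]
where
\[
j_c(x,y)=\begin{cases}
2&\text{if }x(c)=y(c)=\cS,\\
1&\text{if }x(c)\ne y(c)\text{ and neither is }\cN,\\
0&\text{otherwise.}
\end{cases}
\]
Our conventions for the link invariants are fixed in Subsections \ref{ssec:quantum} and \ref{ssec:compare}.

\begin{thmA}
The integer $J(x,y)$ is even, and for every $m\ge1$,
\[
\LG^{m,1}_L(t,q)=t^{-m(w+r)/2}\sum_{x_1,\dots,x_m}\langle x_1\rangle\cdots\langle x_m\rangle\prod_{i<j}q^{J(x_i,x_j)}.
\]
The sum runs over all $m$-tuples of Kauffman states of $D$.
\end{thmA}

For $m=1$ this is Kauffman's formula. The interaction $J$ does not depend on $m$ and contributes no signs. Ishii's conjecture follows, for links as well as knots and in every rank.

\begin{thmB}
Let $L$ be an alternating link and $m\geq 1$. After multiplication by a signed power of $t^{1/2}$, the invariant $\LG^{m,1}_L$ is a Laurent polynomial in $-t$ and $q^2$ with nonnegative coefficients. These coefficients sum to $\det(L)^m$. If $L$ has $|L|$ components and $\LG^{2,1}_L=\sum a_{ij}t_0^it_1^j$, then
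\[
(-1)^{i+j+|L|-1}a_{ij}\ge0\qquad\text{for all }i,j.
\]
\end{thmB}

Theorems A and B are proved in Subsections \ref{ssec:statesum} and \ref{ssec:alternating}.

Behind Theorem A is a planar model which places a braided Hopf algebra in each gap between strands. It applies to all $\gl_{m|n}$ and to the Akutsu--Deguchi--Ohtsuki invariants, and it settles the other two conjectures.

\begin{thmC}
Let $m,n\ge1$, and let $q^2$ be a primitive $m$-th root of unity. For every link $L$,
\[
\LG^{m,n}_L(t,q)=\Delta_L(t^m)^n.
\]
\end{thmC}

\begin{thmD}
Let $m\ge 1$, and let $\zeta=q^2$ be a primitive $(m+1)$-st root of unity. For every link $L$,
\[
\LG^{m,1}_L(t,q)=\ADO^\zeta_L(t).
\]
\end{thmD}

Theorems C and D are proved in Subsection \ref{ssec:roots}. All components carry the same color in these statements. Distinct colors are treated in the remark that ends the paper.

Several ingredients have earlier sources. Knot polynomials were attached to braided Hopf algebras with an automorphism by L\'opez-Neumann and van der Veen \cite{LNV22} and by Garoufalidis and Kashaev \cite{GK23}. Our gap coordinates generalize the vectors $\ell_I$ of \cite{EPV19}. Reading powers of $q$ as rotation numbers is the device of Murakami, Ohtsuki and Yamada \cite{MOY98}; see also the quantum dimer model of \cite{DKOPT25}.

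We do not construct a homology theory. Theorem A supplies generators and gradings for one, and finding the differential remains open.

\subsection{Outline}

Section \ref{sec:prelim} collects the facts we need about braided Hopf algebras and quantum supergroups. Section \ref{sec:gap} defines the gap model and identifies it with the Reshetikhin--Turaev invariant. Section \ref{sec:proofs} proves the four theorems. A reader who accepts Proposition \ref{prop:gap} needs only Subsections \ref{ssec:exterior} and \ref{ssec:operators} to follow it.

\section{Preliminaries}\label{sec:prelim}

\subsection{Braided Hopf algebras and their comodules}\label{ssec:hopf}

References for this subsection are \cite{Tak00,AS02}. We work over a field $\kk$ of characteristic zero, in a braided category $\mathcal C$ whose objects are finite dimensional vector spaces with extra structure. Super signs are regarded as part of the braiding $c$.

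Let $B=B_0\oplus\dots\oplus B_d$ be a graded Hopf algebra in $\mathcal C$, with $B_0=\kk$ and $B_d\ne0$. Write $\mu$ for its product, $\ve$ for its counit, $S$ for its antipode, and $\delta(b)=b_{(1)}\ot b_{(2)}$ for its coproduct. The antipode is invertible, and $B_d$ is a line. Fix a generator $\Lambda$ of $B_d$, and let $\lambda\colon B\to\kk$ be the coefficient of $\Lambda$. Up to scale, $\lambda$ is the only map of right comodules $B\to\kk$. In all our examples there is a scalar $s$ with
\begin{equation}\label{eq:s}
c(b\ot\Lambda)=s^k\,\Lambda\ot b\qquad(b\in B_k).
\end{equation}

Right comodules form a monoidal category. The coaction on $X\ot Y$ is $(1\ot1\ot\mu)(1\ot c\ot1)(\rho_X\ot\rho_Y)$, and $\mu\colon B\ot B\to B$ is a comodule map. A vector $v$ is \emph{coinvariant} if $\rho(v)=v\ot1$. Define $\Phi\colon B^{\ot(p-1)}\to B^{\ot p}$ by
\[
\Phi(b^1\ot\dots\ot b^{p-1})=b^1_{(1)}\ot S(b^1_{(2)})b^2_{(1)}\ot\dots\ot S(b^{p-2}_{(2)})b^{p-1}_{(1)}\ot S(b^{p-1}_{(2)}).
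\]
Let $\ve_i$ denote the counit applied to the $i$-th tensor factor.

\begin{lemma}\label{lem:coinv}\leavevmode
\begin{enumerate}
\item The map $\Phi$ is an isomorphism onto the coinvariants of $B^{\ot p}$.
\item For each $i$, the map $\ve_i$ is injective on these coinvariants.
\item A comodule map $B\ot B\to\kk$ supported in degree $d$ is a multiple of $\lambda\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
The vector $b_{(1)}\ot S(b_{(2)})$ is coinvariant, by the identity $\delta S=(S\ot S)c\delta$ and the antipode axiom. So $\Theta(a\ot b)=a_{(1)}\ot S(a_{(2)})b$ is a comodule map $B_{\rm triv}\ot B\to B\ot B$, where $B_{\rm triv}$ has the trivial coaction. Its inverse is $a\ot b\mapsto a_{(1)}\ot a_{(2)}b$. Iterating gives $B_{\rm triv}^{\ot(p-1)}\ot B\cong B^{\ot p}$. The coinvariants on the left are the vectors with last factor $1$, and on them the isomorphism is $\Phi$. This proves (1). Part (3) follows from $\lambda\mu\Theta=\ve\ot\lambda$ and the uniqueness of $\lambda$.

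For (2), suppose that $v\ne0$ is coinvariant and $\ve_iv=0$. Let $k$ be the least degree occurring in the $i$-th factor of $v$, and let $v_k$ be the corresponding part of $v$. Consider the part of $\ve_i\rho(v)$ whose last factor has degree $k$. It is $v_k$ with its $i$-th factor braided to the right end, so it is nonzero. But $\ve_i\rho(v)=\ve_iv\ot1=0$.
\end{proof}

\subsection{Quantum exterior algebras}\label{ssec:exterior}

The \emph{Nichols algebra} of a braided vector space $X$ is the quotient of the tensor algebra by the kernels of the braided symmetrizers. Every connected graded braided Hopf algebra generated by $X$ in degree one surjects onto it.

Let $T_m$ be the Hecke operator on $\kk^m\ot\kk^m$ given by
\[
T_m(v_i\ot v_j)=\begin{cases}
v_i\ot v_i&i=j,\\
q\,v_j\ot v_i&i<j,\\
q\,v_j\ot v_i+(1-q^2)\,v_i\ot v_j&i>j.
\end{cases}
\]
For an indeterminate $q$, let $B^{m,n}$ be the Nichols algebra of $\kk^m\ot\kk^n$ with braiding $c=-T_m\ot T_n^{-1}$. Write $e_{ia}=v_i\ot v_a$. The kernel of $1+c$ contains the image of $T_m+T_n+q^2-1$. This gives $e_{ia}^2=0$ and, for $i<j$ and $a<b$,
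\begin{align*}
e_{ja}e_{ia}&=-q\,e_{ia}e_{ja},& e_{jb}e_{ia}&=-e_{ia}e_{jb},\\
e_{ib}e_{ia}&=-q\,e_{ia}e_{ib},& e_{ib}e_{ja}&=-e_{ja}e_{ib}+(q^{-1}-q)\,e_{ia}e_{jb}.
\end{align*}
So the squarefree monomials, ordered first by $a$ and then by $i$, span $B^{m,n}$. They form a basis, because the $k$-th symmetrizer has rank $\binom{mn}{k}$ already at $q=1$. In this basis $\mu$, $\delta$, $c^{\pm1}$ and $S^{\pm1}$ have entries in $\Z[q^{\pm1}]$. We use it to specialize $B^{m,n}$ at any nonzero complex $q$.

All the structure maps commute with the action of $U_q(\slm)$ on the first index. As a $U_q(\slm)$-module,
\begin{equation}\label{eq:columns}
B^{m,n}\cong(B^{m,1})^{\ot n},
\end{equation}
with one factor for each value of $a$.

The algebra $B^{m,1}$ has the basis of increasing monomials $e_I$, for $I\subseteq\{1,\dots,m\}$. Let $\inv(I,I')$ be the number of pairs $(i,i')\in I\times I'$ with $i>i'$. Then $e_Ie_{I'}=0$ if $I$ meets $I'$, and
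\begin{equation}\label{eq:ext}
\begin{gathered}
e_Ie_{I'}=(-q)^{\inv(I,I')}e_{I\sqcup I'},\qquad
\delta(e_K)=\sum_{I\sqcup I'=K}(-q)^{\inv(I,I')}e_I\ot e_{I'},\\
S|_{B_k}=(-1)^kq^{k(k-1)},\qquad s=(-1)^mq^{m-1}.
\end{gathered}
\end{equation}
Indeed, expanding $\prod_{k\in K}(e_k\ot1+1\ot e_k)$ in increasing order uses $c(e_i\ot e_j)$ only for $i<j$, which gives $\delta$. The composite $B_k\to B_l\ot B_{k-l}\to B_k$ is then the Gaussian binomial $\binom{k}{l}_{q^2}$, and the formula for $S$ follows from the $q$-binomial theorem. The scalar $s$ is found by braiding $e_1$ past $\Lambda=e_1\cdots e_m$.

For a primitive $(m+1)$-st root of unity $\zeta$, let $B^\zeta=\kk[z]/(z^{m+1})$ be the Nichols algebra of the braiding $c(z\ot z)=\zeta\,z\ot z$. With $\Lambda=z^m$,
\begin{equation}\label{eq:line}
\delta(z^k)=\sum_l\binom{k}{l}_{\zeta}z^l\ot z^{k-l},\qquad S(z^k)=(-1)^k\zeta^{k(k-1)/2}z^k,\qquad s=\zeta^m.
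\end{equation}

\subsection{Quantum $\gl_{m|n}$ and its link invariants}\label{ssec:quantum}

Let $U=U_q(\gl_{m|n})$, with the distinguished simple roots. Grade $U$ by giving the generators $E$ and $F$ of the odd simple root degrees $1$ and $-1$. The other generators have degree $0$ and generate $U_0=U_q(\gl_m\oplus\gl_n)$. We use the following standard facts \cite{KT91,Yam94,GPM10}.
\begin{itemize}
\item The subalgebra $U_{\ge0}$ generated by $U_0$ and $E$ is free over $U_0$, of rank $\binom{mn}{k}$ in degree $k$.
\item Finite dimensional weight modules form a ribbon category. The $R$-matrix is that of $U_0$ plus terms of bidegree $(k,-k)$ with $k>0$.
\item The simple module $V$ whose highest weight is a generic character of $U_0$ has dimension $2^{mn}$ and quantum dimension $0$.
\end{itemize}
Color a $(1,1)$-tangle by $V$, and rescale the braiding $\Rv$ of $V\ot V$ so that curls act by $1$. The tangle then acts on $V$ by a scalar, which is $\LG^{m,n}$ of its closure. Applied to a generic $(m+1)$-dimensional module of unrolled quantum $\mathfrak{sl}_2$, the same recipe gives the Akutsu--Deguchi--Ohtsuki invariant \cite{ADO92,CGP15}.

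We will use only three features of these constructions. Put $V_+=V$ and $V_-=V^*$.

\begin{definition}\label{def:modelled}
The Reshetikhin--Turaev functor of $V$ is \emph{modelled on $B$} if it takes values in right $B$-comodules in $\mathcal C$ and satisfies the following conditions.
\begin{enumerate}
\item $V_\pm=\chi_\pm\ot B$ for one dimensional objects $\chi_\pm$. The braiding $B_k\ot\chi_\pm\to\chi_\pm\ot B_k$ is $s_\pm^k$ times the flip, for some scalars $s_\pm$.
\item Cups, caps and crossings preserve degree, where $\chi_+\ot B_k$ has degree $k$ and $\chi_-\ot B_k$ has degree $k-d$.
\item There are nonzero scalars $\gamma$ and $u$ such that $(1\ot\ve)\Rv(v\ot v')=\gamma u^k\ve(v)v'$ for all $v\in V_+$ and all $v'\in V_+$ of degree $k$.
\end{enumerate}
We set $t=us_+$.
\end{definition}

A cup identifies $\chi_+\ot\chi_-\ot B_d$ with the unit object, so $s_+s_-s=1$.

Conventions in the literature differ by inverting variables and taking mirror images. We choose ours so that the next lemma holds as stated.

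\begin{lemma}\label{lem:modelled}
The functor defining $\LG^{m,n}$ is modelled on $B^{m,n}$. The functor defining the Akutsu--Deguchi--Ohtsuki invariant is modelled on $B^\zeta$ for a primitive $(m+1)$-st root of unity $\zeta$; we denote that invariant by $\ADO^\zeta$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the category of weight supermodules over $U_0$. The projection $U_{\ge0}\to U_0$ exhibits $U_{\ge0}$ as the bosonization of a connected graded Hopf algebra $N$ in Yetter--Drinfeld modules over $U_0$ \cite{Rad85,Maj94}. The algebra $N$ is generated by $N_1$, and $N_1$ is the odd module $\kk^m\ot(\kk^n)^*$ generated by the extremal vector $E$. The coaction of $U_0$ on $E$ is given by a group-like element. It therefore agrees on $E$, hence on $N$, with the coaction defined by one of the two braidings of $\mathcal C$. So $N$ is a Hopf algebra in $\mathcal C$.

Restriction is now a monoidal functor from $U$-modules to $N$-modules in $\mathcal C$. Equivalently, it lands in comodules over a dual Hopf algebra $B$, for one of the braidings of $\mathcal C$. We may take these to be right comodules: reversing the tensor product only turns diagrams over about the vertical axis.

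The odd simple root is isotropic, and the invariant form has opposite signs on $\gl_m$ and $\gl_n$. So the braiding of $B_1=N_1^*$ is $-T_m\ot T_n^{-1}$, after reordering bases and possibly inverting $q$. The subalgebra generated by $B_1$ surjects onto $B^{m,n}$. Since $\dim B=2^{mn}$, we get $B=B^{m,n}$.

Let $\chi_+$ be the highest weight line of $V$, and let $\ve\colon V\to\chi_+$ be the projection. As $V$ is simple, its coinvariants are $\chi_+$. The comodule map $(\ve\ot1)\rho\colon V\to\chi_+\ot B$ is injective on coinvariants, hence injective. It is an isomorphism by dimension. The same argument applies to $V^*$. This gives (1), and (2) holds because morphisms preserve weights.

The projection $\ve$ kills the image of every element of $U$ of negative degree. So for one of the two crossings, only the $R$-matrix of $U_0$ contributes to $(1\ot\ve)\Rv$. On $\chi_+\ot V$ that $R$-matrix acts by a character of the weight. This gives (3), and our mirror convention is that this crossing is the positive one.

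For unrolled $\mathfrak{sl}_2$ the argument is the same, with $U_0$ the Cartan part and $N=\kk[E]/(E^{m+1})$.
\end{proof}

\section{The gap model}\label{sec:gap}

\subsection{Operators on gaps}\label{ssec:operators}

Let $B$ be as in Subsection \ref{ssec:hopf}. Let $\varphi$ act on $B_k$ by $t^k$, and let $\widetilde S$ act on $B_k$ by $s^{-k}S$.

Put $D$ in Morse position, with both strands pointing upward at every crossing. A horizontal line meeting $D$ in $p$ points is cut into $p+1$ \emph{gaps}. We attach a copy of $B$ to each gap. Reading upward, the elementary pieces of $D$ act on the gaps adjacent to them by
\begin{align*}
\sigma(a\ot b\ot g)&=a_{(1)}\ot a_{(2)}\,\varphi\big(S(b)g_{(1)}\big)\ot g_{(2)},\\
\sigma^{-1}(a\ot b\ot g)&=a_{(1)}\ot S^{-1}\Big(\varphi^{-1}\big(S(a_{(2)})b\big)\,S(g_{(1)})\Big)\ot g_{(2)},\\
\mathrm{cup}(g)&=g_{(1)}\ot\Lambda\ot g_{(2)},\\
\mathrm{cap}(a\ot b\ot g)&=\ve(b)\,\lambda\big(\widetilde S(a_{(2)})g\big)\,a_{(1)}.
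\end{align*}
Here $\sigma$ is assigned to a positive crossing. Its inverse, computed from the antipode axiom, is assigned to a negative crossing. The operators for cups and caps do not depend on orientation.

Each formula is planar: it splits and multiplies adjacent tensor factors and never exchanges two of them. The composite of the operators of $D$ sends $1\ot1$ to a multiple of itself. We call that multiple $Z_B(D;t)$.

\subsection{Comparison with the Reshetikhin--Turaev invariant}\label{ssec:compare}

\begin{proposition}\label{prop:gap}
Suppose that the Reshetikhin--Turaev functor of $V$ is modelled on $B$, and that curls act by $1$. Then $\gamma^2=t^{-d}$, and $D$ acts on $V$ by the scalar $\gamma^{w+r}Z_B(D;t)$.
\end{proposition}

\begin{proof}
\emph{Step 1: removing the characters.}
For a sign sequence $P=(P_1,\dots,P_p)$, let $V_P=V_{P_1}\ot\dots\ot V_{P_p}$. Fix generators of $\chi_\pm$. Define $\iota\colon V_P\to B^{\ot p}$, on vectors whose $B$-degrees are $(k_1,\dots,k_p)$, as multiplication by
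\[
\prod_{i<j}s_+^{k_i'P_j}\prod_{i<j,\ P_j=-1}s^{-k_i}.
\]
Here $k_i'=k_i$ if $P_i=1$, and $k_i'=k_i-d$ if $P_i=-1$. Since $s_-=s_+^{-1}s^{-1}$, this factor is a constant times $\prod_{i<j}s_{P_j}^{k_i}$. The latter is the effect of braiding all the $\chi$'s to the left. So $\iota$ is an isomorphism of comodules.

A crossing preserves $k_i+k_{i+1}$. Under $\iota$ it therefore remains an operator on two adjacent factors, and Definition \ref{def:modelled}(3) becomes
\begin{equation}\label{eq:cross}
(1\ot\ve)\Rv=\gamma\,(\ve\ot\varphi).
\end{equation}
By Lemma \ref{lem:coinv}, an isolated cup becomes a multiple of $\Lambda_{(1)}\ot S(\Lambda_{(2)})$, and an isolated cap becomes a multiple of $\lambda\mu$. When other strands are present, let $\ell$ be the total $B$-degree to the left of the cup or cap. Let $h$ be the number of downward strands to its right. The sums of $k_i'$ and of $P_i$ over its two legs vanish, so no further power of $s_+$ appears. The cup acquires the factor $s^{-\ell-dh}$, and the cap acquires $s^{\ell+dh}$.

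\emph{Step 2: passing to gaps.}
Add a factor $1\in B$ at each end of $B^{\ot p}$. By Lemma \ref{lem:coinv}(1), a coinvariant vector is then $\Phi$ of a vector in the $p+1$ gaps, with $1$ in the two outer gaps. By Lemma \ref{lem:coinv}(2), an equality of coinvariants may be checked after applying $\ve$ in any one position. In the formulas below we display only the factors coming from the gaps involved.

At a positive crossing with adjacent gaps $a,b,g$, apply $\ve$ to the right outgoing strand. By \eqref{eq:cross}, the vector $\Rv\Phi(a\ot b\ot g)$ becomes
\[
\gamma\; a\ot\varphi\big(S(b)g_{(1)}\big)\ot S(g_{(2)}).
\]
The same counit sends $\Phi(a'\ot b'\ot g')$ to $a'_{(1)}\ot S(a'_{(2)})b'\ot S(g')$. Substituting $\sigma(a\ot b\ot g)$ and using the antipode axiom, we obtain $\Rv\Phi=\gamma\,\Phi\sigma$.

At a cup in a gap $g$, apply $\ve$ to the left leg. Inserting $\Lambda_{(1)}\ot S(\Lambda_{(2)})$ into $\Phi(g)$ gives $g_{(1)}\ot S(\Lambda)\ot S(g_{(2)})$. The vector $\Phi(\mathrm{cup}(g))$ gives $g_{(1)}\ot S(\Lambda)g_{(2)}\ot S(g_{(3)})$. These agree, because $S(\Lambda)$ has top degree.

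At a cap, $\lambda\mu$ sends $\Phi(a\ot b\ot g)$ to
\[
\ve(b)\,\lambda\big(S(a_{(2)})g_{(1)}\big)\;a_{(1)}\ot S(g_{(2)}).
\]
Applying $\ve$ to the strand on the right, we see that the merged gap carries $\ve(b)\lambda(S(a_{(2)})g)\,a_{(1)}$.

The last two computations hold with the factors $s^{\mp(\ell+dh)}$ included. There $\ell$ is the degree of $g_{(1)}$, respectively $a_{(1)}$, plus the degrees of all gaps further left.

To remove these factors, let $\nu$ be the sum, over all gaps, of the degree of the gap times the number of downward strands to its right. Crossings preserve $\nu$. A cup increases it by $\ell+dh$, and by a further $d$ if its right leg points down. A cap decreases it by $\ell+dh+\deg a_{(2)}$. Now use $\Phi\circ s^{-\nu}$ in place of $\Phi$. In these coordinates crossings act by $(\gamma\sigma)^{\pm1}$, cups act by $\alpha\cdot\mathrm{cup}$, and caps act by $\beta\cdot\mathrm{cap}$. The scalars $\alpha_{+-},\alpha_{-+},\beta_{+-},\beta_{-+}$ depend only on the orientations of the two legs, listed from left to right.

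\emph{Step 3: the scalars.}
A zigzag with its cup on the right has $Z_B=1$, with either orientation. Hence $\alpha_{-+}\beta_{+-}=\alpha_{+-}\beta_{-+}=1$. A positive curl on the left of an upward strand has $Z_B=1$, and a negative one has $Z_B=t^{-d}$. Hence
\[
\gamma\,\alpha_{-+}\beta_{-+}=1=\gamma^{-1}t^{-d}\alpha_{-+}\beta_{-+},
\]
and so $\gamma^2=t^{-d}$. The diagram $D$ has equally many cups and caps, and $r$ is the number of cups of type $+-$ minus the number of caps of type $-+$. The product of all the scalars is therefore $\gamma^w(\alpha_{-+}\beta_{-+})^{-r}=\gamma^{w+r}$. Evaluating on the coinvariant line of $V$ finishes the proof.
\end{proof}

We can now finish fixing conventions. Since $w+r\equiv|L|-1\pmod 2$, the sign of $\gamma$ affects only an overall factor $(-1)^{|L|-1}$. We take $\gamma=t^{-d/2}$, so that
\begin{equation}\label{eq:main}
\begin{aligned}
\LG^{m,n}_L&=t^{-mn(w+r)/2}Z_{B^{m,n}}(D;t),\\
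\ADO^\zeta_L&=t^{-m(w+r)/2}Z_{B^\zeta}(D;t).
\end{aligned}
\end{equation}
We normalize $\Delta_L$ as $\LG_L^{1,1}$.

The variables can be read off from $\Rv$, which acts on the coinvariants of $V\ot V$ by $\gamma\varphi S$. Thus $-t$ is the ratio of its eigenvalues in degrees one and zero. In the notation of \cite{DIL05}, this means $t=\tau^{\pm2}$. For $\LG^{2,1}$ the eigenvalues are $t^{-1},-1,tq^2$, which are the usual $t_0,-1,t_1$ of \cite{Ish06}.

\section{Proofs of the main results}\label{sec:proofs}

\subsection{The state sum}\label{ssec:statesum}

The formulas of Subsection \ref{ssec:operators} define a planar graph $G$ with upward edges. It has an edge running up each gap, a split for each use of $\delta$, and a merge for each use of $\mu$. It has a source $\Lambda$ inside each cup and a sink $\lambda$ above each cap. It has free ends at the bottom, at the top, and under each cap. At a crossing, edges from the corners $\cW,\cS,\cE$ merge into the edge that enters the corner $\cN$.

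A \emph{flow} is a labeling of the edges by $0$ and $1$ that is conserved at splits and merges, equals $1$ at sources and sinks, and equals $0$ at free ends. Given a flow, mark at each crossing the corner from which it arrives. If it does not pass through the crossing, mark $\cN$.

\begin{lemma}\label{lem:flows}
This is a bijection from flows to Kauffman states.
\end{lemma}

\begin{proof}
As $D$ is connected, its regions are simply connected, and the part of $G$ in each region is a tree. Sweep a bounded region upward. A component of the tree is born at each source and at each $\cN$ corner, and two components join at each sink. So there is one more birth than there are sinks. Regard each birth as supplying one unit of flow, and each sink and each mark as absorbing one. Conservation shows that the region has exactly one mark. An unbounded region has an additional birth at the bottom which supplies nothing, so it has no mark.

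Conversely, fix a state and an edge of one of the trees. Delete the edge, and apply the same count to the component containing its lower end. In a bounded region, the edge must be labeled $0$ if this component contains the mark, and $1$ otherwise. In an unbounded region the same holds with the bottom end in place of the mark. These labels form a flow, and it is the only flow with the given marks.
\end{proof}

The next lemma is Kasteleyn's parity argument \cite{Kas63}.

\begin{lemma}\label{lem:even}
For any two states, $J(x,y)$ is even.
\end{lemma}

\begin{proof}
Let $H$ be the planar bipartite graph whose vertices are the crossings and the regions, and whose edges are the corners. A loop of $(x,y)$ is a cycle in $H$, say of length $2l$. Suppose that it encloses $n_0$ vertices, $n_1$ edges and $n_2$ faces. The number $n_0$ is even, since $x$ matches the enclosed vertices with one another.

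Each enclosed face is a quadrilateral surrounding an edge of $D$, and exactly one of its sides is an $\cN$ corner. So the number of $\cN$ corners on the loop is congruent to $n_2$ modulo $2$. From $n_0-n_1+n_2=1$ and $4n_2=2l+2n_1$ we get $n_2\equiv l+1$. Hence the loop avoids $\cN$ at an odd number of its $l$ crossings. These are the crossings with $j_c=1$. Together with its contribution $\pm1$ to $\rot(x,y)$, each loop thus contributes an even number to $J(x,y)$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Expand $Z_{B^{m,1}}(D;t)$ in the basis $e_I$. A nonzero term labels the edges of $G$ by subsets of $\{1,\dots,m\}$, in such a way that the edges containing a given $i$ form a flow. By Lemma \ref{lem:flows}, the terms correspond to the $m$-tuples $(x_1,\dots,x_m)$ of Kauffman states. We compute the weight of one term from \eqref{eq:ext}. There are three contributions.

\emph{Splits and merges.} Fix $i<j$, and put $x=x_i$ and $y=x_j$. Consider the edges that contain exactly one of $i$ and $j$. Orient them upward if they contain $j$ and downward if they contain $i$. They form disjoint oriented simple closed curves, isotopic to the loops of Subsection \ref{ssec:pairs}. The local maxima of these curves are the merges at which $i$ and $j$ arrive from different sides. The local minima are the corresponding splits.

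At such a vertex the pair contributes $1$ to the exponent of $-q$ if $j$ is on the left, and $0$ otherwise. Write this as $\frac12\pm\frac12$. The sign is $+$ exactly when the curve turns clockwise. Since maxima and minima are equal in number, the total contribution of the pair is
\[
\rot(x,y)+\#\{\text{local maxima}\}.
\]
The maxima lie at caps and at crossings. There is one at a crossing $c$ exactly when $j_c(x,y)=1$.

\emph{Caps.} On $B_k$ we have $\widetilde S=(-q)^{-k(m-k)}$. This contributes $-1$ for each pair that has a local maximum at the cap. So the maxima at caps drop out.

\emph{Crossings.} Let $k_\cW,k_\cS,k_\cE$ be the numbers of states that mark the corners $\cW,\cS,\cE$, and let $k$ be their sum. At a positive crossing, $\varphi$ and $S$ contribute
\[
(-t)^{k_\cS}\,t^{k_\cE}\,q^{2\binom{k_\cS}{2}}.
\]
This is the product of the local weights, times $q^2$ for each pair with both marks at $\cS$. Including the local maximum, a pair contributes $j_c$ to the exponent of $-q$. At a negative crossing the contribution is
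\[
(-t^{-1})^{k_\cS}\,t^{-k_\cW}\,q^{2\binom{k_\cW}{2}+2\binom{k_\cE}{2}-2\binom{k}{2}}.
\]
This is the product of the local weights, times $q^{-2}$ for each pair with $j_c\ne0$. Including the local maximum, a pair contributes $-j_c$.

The term is therefore $\prod_i\langle x_i\rangle\prod_{i<j}(-q)^{J(x_i,x_j)}$. The theorem follows from Lemma \ref{lem:even} and \eqref{eq:main}.
\end{proof}

\begin{example*}
Take the positive two-strand braid with three crossings and close its right strand. Then $w=3$ and $r=1$. There are three states $y_0,y_1,y_2$. The state $y_k$ marks $\cS$ at the top $k$ crossings, $\cE$ at the next one, and $\cN$ at the rest. So $\langle y_k\rangle=t(-t)^k$ and $J(y_k,y_k)=2k$. For $k<l$, the values of $J(y_k,y_l)$ and $J(y_l,y_k)$ are $2k$ and $2k+2$ in some order. Theorem A gives
\begin{align*}
\LG^{2,1}&=t^{-2}-(1+q^2)t^{-1}+(1+2q^2)-(q^2+q^4)t+q^4t^2\\
&=1+2t_0t_1-(1+t_0t_1)(t_0+t_1)+t_0^2+t_1^2,
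\end{align*}
which is the known value for the trefoil.
\end{example*}

\subsection{Alternating links}\label{ssec:alternating}

\begin{proof}[Proof of Theorem B]
If $L$ has a disconnected diagram, then $\LG^{m,1}_L$ and $\det(L)$ vanish. So let $D$ be connected and alternating.

Number the regions so that the index increases by one when a strand is crossed from its right to its left. At a crossing, the corners $\cN$ and $\cS$ have the same index $i$, the corner $\cW$ has index $i+1$, and the corner $\cE$ has index $i-1$. Since $D$ is alternating, we may shift the numbering so that the crossing is positive exactly when $i$ is odd.

Put $f(i)=(-1)^{\lceil i/2\rceil}$. At $t=-1$ all local weights are $1$, except for $\cE$ at a positive crossing and $\cW$ at a negative crossing, which are $-1$. In every case the weight of a corner of index $i'$ equals $f(i')f(i)$. A state uses each crossing once and each bounded region once. So the value of $\langle x\rangle$ at $t=-1$ is a sign $\eta$ that does not depend on $x$. That is, $\langle x\rangle=\eta(-t)^{a(x)}$ for some integer $a(x)$.

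Theorem A now reads
\[
\eta^m\,t^{m(w+r)/2}\,\LG_L^{m,1}=\sum_{x_1,\dots,x_m}(-t)^{\sum_i a(x_i)}\,(q^2)^{\sum_{i<j}J(x_i,x_j)/2}.
\]
The right side has nonnegative coefficients. They sum to the $m$-th power of the number of states, and the case $m=1$ shows that this number is $|\Delta_L(-1)|=\det(L)$.

For $m=2$ we have $\eta^2=1$ and $t_0^it_1^j=t^{j-i}q^{2j}$. Since $w+r\equiv|L|-1\pmod2$, it follows that $(-1)^{i+j+|L|-1}a_{ij}\ge0$.
\end{proof}

\subsection{Roots of unity}\label{ssec:roots}

Let $q$ be a complex number with $q^2\ne0,1$. After specialization, $Z_{B^{m,n}}(D;t)$ is a composite of $U_q(\slm)$-module maps that starts and ends at the trivial module. This allows us to discard part of $B^{m,n}$.

\begin{lemma}\label{lem:negligible}
Let $M$ be a finite dimensional $U_q(\slm)$-module with $\operatorname{End}(M)=\C$ and quantum dimension $0$. For finite dimensional modules $X$ and $Y$, every composite of module maps $\C\to X\ot M\ot Y\to\C$ is zero.
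\end{lemma}

\begin{proof}
By duality and the pivotal structure, the composite is the quantum trace of an endomorphism of $M$. That endomorphism is a scalar.
\end{proof}

\begin{proof}[Proof of Theorem C]
Let $q^2$ be a primitive $m$-th root of unity, and let $B$ be the specialization of $B^{m,n}$. Put $\omega_a=e_{1a}\cdots e_{ma}$. By \eqref{eq:columns} we have $B=\overline B\oplus B'$. Here $\overline B$ is spanned by the $2^n$ ordered products of distinct $\omega_a$, and is a trivial $U_q(\slm)$-module. The module $B'$ is a sum of tensor products, each of which has a factor $B^{m,1}_k$ with $0<k<m$. Such a factor is simple, and its quantum dimension is a unit times $\binom{m}{k}_{q^2}=0$. For $m=1$ we simply have $B'=0$.

Define structure maps and a braiding on $\overline B$ by restricting those of $B$ and projecting along $B'$. By Lemma \ref{lem:negligible}, a map between trivial modules vanishes if it factors through a tensor product with a factor $B'$. So the projection onto $\overline B$ may be inserted on every edge of a composite without changing it. It follows that $\overline B$ is a braided Hopf algebra. It also follows that
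\begin{equation}\label{eq:compress}
Z_B(D;t)=Z_{\overline B}(D;t^m),
\end{equation}
where each $\omega_a$ is now given degree one. The $\omega_a$ generate $\overline B$, and they are primitive for degree reasons.

We compute their braiding. The subalgebra generated by $e_{1a},\dots,e_{ma}$ is a copy of $B^{m,1}$. So by \eqref{eq:ext}, the braiding acts on $\omega_a\ot\omega_a$ by
\[
(-1)^mq^{m(m-1)}=(-1)^m(-1)^{m-1}=-1.
\]
This scalar is the combined effect of the signs and of $T_m$, because $T_n$ fixes $v_a\ot v_a$.

For $a\ne b$, there is a further factor from braiding $v_a^{\ot m}$ past $v_b^{\ot m}$ with $T_n^{-1}$. Terms in which a block contains both $v_a$ and $v_b$ lie in $B'\ot B'$. The coefficient of $v_b^{\ot m}\ot v_a^{\ot m}$ is $q^{-m^2}$. The coefficient of $v_a^{\ot m}\ot v_b^{\ot m}$ can only come from the $m$-th term of the $R$-matrix of the $U_q(\mathfrak{sl}_2)$ acting on $\langle v_a,v_b\rangle$. Up to a unit and the order of the factors, that term is
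\[
(q-q^{-1})^m\,[m]!\;E^{(m)}\ot F^{(m)}.
\]
The divided powers have integral matrix entries, and $(q-q^{-1})[m]=q^m-q^{-m}=0$. So this coefficient vanishes.

Put $q'=q^{-m^2}$, which is $\pm1$. We have shown that
\[
c(\omega_a\ot\omega_a)=-\omega_a\ot\omega_a,\qquad c(\omega_a\ot\omega_b)=-q'\,\omega_b\ot\omega_a\quad(a\ne b).
\]
This is the braiding $-T_n$ at the parameter $q'$. Its Nichols algebra is the specialization of $B^{n,1}$ at $q'$, which has dimension $2^n$. The surjection from $\overline B$ onto it is therefore an isomorphism.

Since $J$ is even, Theorem A at the parameter $q'$ gives
\[
Z_{\overline B}(D;t^m)=Z_{B^{1,1}}(D;t^m)^n.
\]
The theorem follows from \eqref{eq:main} and \eqref{eq:compress}.
\end{proof}

\begin{proof}[Proof of Theorem D]
For $m=1$ the algebras $B^{1,1}$ and $B^{\zeta}$ coincide, so let $m\ge2$. By Theorem A, the invariant $\LG^{m,1}$ depends only on $\zeta=q^2$. We may therefore assume that $q^{m+1}=(-1)^m$. This is automatic for odd $m$, and it is a choice of square root for even $m$. Let $B$ be the specialization of $B^{m,1}$. By \eqref{eq:ext}, it has $s=\zeta^m$.

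Put $X=B_1$. Since $\zeta\ne-1$, the module $X\ot X$ is the sum of the eigenspaces of $c$ for $\zeta$ and $-1$. The second eigenspace is the quantum symmetric square $M$. As $[2]\ne0$, the vectors of $M$ killed by all the raising operators form a line, and this line generates $M$. So $\operatorname{End}(M)=\C$. The quantum dimension of $M$ is $[m][m+1]/[2]=0$.

Pass to the quotient of the module category by the tensor ideal generated by $M$. By Lemma \ref{lem:negligible}, the trivial module still has endomorphism ring $\C$, so $Z_B(D;t)$ may be computed there.

In the quotient, $c$ acts on $X\ot X$ by the scalar $\zeta$. Consider the iterated product $X^{\ot k}\to B_k$ and the iterated coproduct $B_k\to X^{\ot k}$. Both of their composites equal $\prod_{i=1}^k(1+\zeta+\dots+\zeta^{i-1})$, which is nonzero for $k\le m$. We use the product to identify $B_k$ with $X^{\ot k}$. Then $\mu$ is the identity whenever the total degree is at most $m$. The maps $\delta$ and $S$ are given by the scalars in \eqref{eq:line}.

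It remains to consider the isomorphism $\Lambda\colon\C\to X^{\ot m}$. The braiding of $X$ past $X^{\ot m}$ is the scalar $\zeta^m=s$. So \eqref{eq:s} says that $1_X\ot\Lambda=\Lambda\ot1_X$. Inserting $\Lambda$ in any position therefore gives the same isomorphism $X^{\ot k}\to X^{\ot(k+m)}$, and applying $\lambda$ in any position gives its inverse.

Now fix the degree on every edge of $G$. The corresponding term of $Z_B(D;t)$ is the product of the scalars by which $\delta$, $S^{\pm1}$, $\widetilde S$ and $\varphi^{\pm1}$ act. The corresponding term of $Z_{B^\zeta}(D;t)$ is the same product. Hence $Z_B=Z_{B^\zeta}$, and the theorem follows from \eqref{eq:main}.
\end{proof}

\begin{remark*}
The components of $L$ may also be given different parameters $t_i$. Steps 1 and 2 of Proposition \ref{prop:gap} apply with one scalar $s_+$ for each color, and with $\varphi$ defined at each crossing by the parameter of the upper strand. Step 3 applies to each component separately. The scalars at crossings between different components multiply to a factor that depends only on the colors and the linking numbers. The proof of Theorem D compares the two gap models term by term. It therefore gives the multivariable form of the conjecture as well, once this linking factor is divided out on both sides.
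\end{remark*}

\end{document}
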